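\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{tm}{Theorem}[section]
\newtheorem{lemma}[tm]{Lemma}
\newtheorem{prop}[tm]{Proposition}
\newtheorem{cor}[tm]{Corollary}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\gab}{\cG(g,\alpha,\beta)}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\begin{abstract}
Let $g$ be a continuous, integrable, bell-shaped function. We prove that the functions $e^{2\pi i\beta lt}g(t-\alpha k)$, $k,l\in\bZ$, form a frame for $L^2(\bR)$ exactly when $\alpha\beta<1$. Neither symmetry nor a rate of decay is assumed. The class contains the continuous totally positive functions in $L^1(\bR)$, all stable densities, and the gamma densities of real order greater than one. The proof is elementary and gives an explicit lower frame bound.
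\end{abstract}

\title{Bell-Shaped Functions and Gabor Frames}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A basic question of time-frequency analysis, which originates with von Neumann and Gabor, is how densely a single function must be shifted in time and frequency in order to represent every signal in a stable way. A necessary density is known for all windows. The windows for which this density is also sufficient are rare, and so far most of them have come from total positivity.

We write $M_\xi T_xg(t)=e^{2\pi i\xi t}g(t-x)$. For $g\in L^2(\bR)$ and $\alpha,\beta>0$, the family $\gab=\{M_{\beta l}T_{\alpha k}g:k,l\in\bZ\}$ is a \emph{Gabor frame} if
\begin{equation}\label{eq:frame}
C_1\|f\|_2^2\le\sum_{k,l\in\bZ}|\langle f,M_{\beta l}T_{\alpha k}g\rangle|^2\le C_2\|f\|_2^2,\qquad f\in L^2(\bR),
\end{equation}
with constants $C_1,C_2>0$. The \emph{frame set} $\cF(g)$ consists of all pairs $(\alpha,\beta)$ with this property. It always lies in the region $\alpha\beta\le1$. If $g$ is continuous and $\sum_k\sup_{[k,k+1]}|g|<\infty$, then it lies in the region $\alpha\beta<1$ by the Balian--Low theorem; see \cite{heil07}.

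Lyubarskii \cite{lyub92} and Seip and Wallst\'en \cite{SW92} showed that the frame set of the Gaussian fills this region. The examples found next \cite{janssen96,JS02} were \emph{totally positive}, meaning that $\det(g(x_j-y_k))_{j,k=1}^n\ge0$ whenever $x_1<\dots<x_n$ and $y_1<\dots<y_n$. By Schoenberg's theorem \cite{sch51}, an integrable function of this kind is a multiple of a probability density $p$ whose Fourier transform $\hat p(\xi)=\int p(t)e^{-2\pi i\xi t}\,dt$ is
\begin{equation}\label{eq:polya}
\hat p(\xi)=e^{-\gamma\xi^2-2\pi i\tau\xi}\prod_j\frac{e^{2\pi i\nu_j\xi}}{1+2\pi i\nu_j\xi},
\end{equation}
where $\gamma\ge0$, $\tau\in\bR$, $\nu_j\in\bR\setminus\{0\}$, and $\sum_j\nu_j^2<\infty$. The frame set was determined for finite products in \cite{GS13,GRS18}. Gr\"ochenig \cite{Gr23} treated all totally positive functions for rational $\alpha\beta$. De Dios Pont, Gr\"ochenig, Liehr, Shafkulovska, and Taylor \cite{DGLST} then removed the rationality and so proved a conjecture from \cite{GS13,Gr14}.

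\begin{tm}[\cite{DGLST}]\label{old}
If $g\in L^1(\bR)$ is non-zero, continuous, and totally positive, then $\cF(g)=\{(\alpha,\beta)\in\bR_+^2:\alpha\beta<1\}$.
\end{tm}

Total positivity is a rigid condition. It forces $g$ to decay exponentially and $1/\hat g$ to be entire. Thus Theorem~\ref{old} applies to the function $t^{s-1}e^{-t}\chi_{(0,\infty)}(t)$ for $s=2,3,\dots$, but not for the values of $s$ in between, and it applies to no window with a heavy tail. We will show that the shape of the graph of $g$ alone is enough to determine the frame set.

By Rolle's theorem, the $n$-th derivative of a non-zero smooth function $g\ge0$ that vanishes at $\pm\infty$ changes its sign at least $n$ times. If it does so exactly $n$ times for every $n$, then $g$ is \emph{strictly bell-shaped}. We call a function $g\ge0$, smooth or not, \emph{bell-shaped} if its convolution with every Gaussian is strictly bell-shaped. (The term in \cite{Kwa20,KS22} is ``weakly bell-shaped''. For smooth functions the two notions agree.) Our main result is the following.

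\begin{tm}\label{new}
Let $g$ be a bounded, integrable, bell-shaped function. Then $\gab$ is a frame for $L^2(\bR)$ whenever $\alpha\beta<1$. If $g$ is continuous, then
\[
\cF(g)=\{(\alpha,\beta)\in\bR_+^2:\alpha\beta<1\}.
\]
\end{tm}

The first two hypotheses cannot be dropped. Indeed, the upper bound in \eqref{eq:frame} implies that $g$ and $\hat g$ are essentially bounded \cite{Dau90}, and a non-negative function in $L^2(\bR)$ with bounded Fourier transform is integrable. Hence all other bell-shaped functions in $L^2(\bR)$ have an empty frame set.

Integrable totally positive functions are bell-shaped, so Theorem~\ref{new} contains Theorem~\ref{old}. The following functions are also bell-shaped \cite{Kwa20,KS22}. For generalized gamma convolutions, see \cite{Bon92}.

\begin{cor}\label{examples}
Each of the following windows, and also its Fourier transform, generates a Gabor frame if and only if $\alpha\beta<1$:
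\begin{itemize}
\item[(i)] the density of a stable law of arbitrary index and skewness;
\item[(ii)] $t^{s-1}e^{-t}\chi_{(0,\infty)}(t)$ and $t^{-s}e^{-1/t}\chi_{(0,\infty)}(t)$ for real $s>1$;
\item[(iii)] $(1+t^2)^{-s}$ for real $s>1/2$;
\item[(iv)] every continuous density of an extended generalized gamma convolution, for instance the log-normal density;
\item[(v)] the convolution of any of these with a totally positive density.
\end{itemize}
\end{cor}

The Fourier transforms include $e^{-|t|^s}$ for $0<s\le2$ and the powers $(1+it)^{-s}$, $s>1$, of the Cauchy kernel.

We rely on the description of bell-shaped functions by Kwa\'snicki \cite{Kwa20} and Kwa\'snicki and Simon \cite[Section~1.2]{KS22}. For integrable functions it says that $g$ is bell-shaped if and only if
\begin{equation}\label{eq:bell}
\hat g(\xi)=\hat p(\xi)\int_\bR\frac{d\mu(\nu)}{1+2\pi i\nu\xi},
\end{equation}
where $\mu\neq0$ is a finite positive measure and $p$ is a probability measure of the form \eqref{eq:polya}, possibly a point mass. In other words, $g$ is the convolution of $p$ with an arbitrary mixture of left and right exponential distributions and of the point mass $\delta_0$.

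Theorem~\ref{new} follows from an inequality for translates along an arbitrary set. Its hypothesis is a gap condition, as in Ingham's inequality for exponentials \cite{Ing36}.

\begin{tm}\label{gap}
Let $g$ be bounded, integrable, and bell-shaped, and let $0<\alpha<d$. Let $\Lambda\subseteq\bR$ be a set whose points have mutual distance at least $d$. Then there is a constant $A>0$ such that, for almost every $x$ and all $c\in\ell^2(\Lambda)$,
\begin{equation}\label{eq:main}
\sum_{j\in\bZ}\Big|\sum_{\lambda\in\Lambda}c_\lambda\,g(x+\alpha j-\lambda)\Big|^2\ge A^2\|c\|_2^2 .
\end{equation}
Unless $g$ is a Gaussian, the factorization \eqref{eq:bell} can be chosen so that $\mu(\bR\setminus\{0\})>0$, and then one may take
\begin{equation}\label{eq:A}
A=\frac1{32}\,\Big|\hat p\Big(\frac1{2\alpha}\Big)\Big|^2\int_{\nu\ne0}\frac{e^{-\alpha/|\nu|}}{|\nu|}\Big(1-e^{-2(d-\alpha)/|\nu|}\Big)\,d\mu(\nu).
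\end{equation}
\end{tm}

With $d=1/\beta$ we obtain the lower frame bound $C_1=A^2/\beta$ in Theorem~\ref{new}. For fixed $\alpha$ it is of the order $(1-\alpha\beta)^2$ near the critical density; we do not claim that this order is optimal. Theorem~\ref{gap} also gives non-uniform Gabor Riesz sequences and an interpolation theorem for shift-invariant spaces (Corollary~\ref{interp}).

The proofs in \cite{Gr23,DGLST} use the theorem of de Boor, Friedland, and Pinkus \cite{BFP82} on infinite totally positive matrices. That theorem is not available here, because forming the mixture in \eqref{eq:bell} destroys total positivity. We need a property that survives sums. We therefore test the samples in \eqref{eq:main} against a sequence that depends on $c$ and $p$ but not on $\mu$, and we show that every $\nu$ contributes with the same sign. The contribution of $\nu$ is the signed area of a polygon inscribed in the plane curve $(W,W')$, for a suitable function $W$. The main point is that a strengthened form of the positivity of this area is preserved under convolution with truncated exponentials. We use no Zak transform, spectral invariance, or Fredholm theory, and rational and irrational lattices are treated alike. In particular we obtain a new proof of Theorem~\ref{old}, except for the Gaussian itself, for which we quote \cite{SW92}.

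Apart from Theorem~\ref{old}, the closest earlier results are those of Belov, Kulikov, and Lyubarskii \cite{BKL23} and of Belov and Kulikov \cite{BK25}. The first determines the frame set of rational Herglotz functions. After a Fourier transform, this is the case of \eqref{eq:bell} in which $p=\delta_0$ and $\mu$ has finite support in a half-line. The second treats a large class of decreasing functions on a half-line. All these windows have a jump, and they generate frames for $\alpha\beta=1$ as well. In a different direction, the frame set of the first Hermite function was recently found in \cite{FP26,LST26}. For the general theory we refer to \cite{book,heil07}.

Section~2 reduces Theorem~\ref{new} to Theorem~\ref{gap} and introduces truncated exponentials and the area form. In Section~3 we prove the positivity of this form for a single exponential. In Section~4 we show that the positivity is preserved by the totally positive factor, and we complete the proofs.

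\section{Tools}

For $\nu\ne0$ let $e_\nu(t)=|\nu|^{-1}e^{-t/\nu}\chi_{(0,\infty)}(t/\nu)$, and let $e_0=\delta_0$. Then $\hat e_\nu(\xi)=(1+2\pi i\nu\xi)^{-1}$, and \eqref{eq:bell} reads $g=\int p*e_\nu\,d\mu(\nu)$. In the sense of distributions,
\begin{equation}\label{eq:ode}
e_\nu+\nu e_\nu'=\delta_0 .
\end{equation}
We identify integrable functions with measures and write $\|\sigma\|$ for the total variation of a measure $\sigma$.

\subsection{Reduction.}\label{sec:red}
A bell-shaped function is unimodal after a change on a null set \cite[Section~2]{Kwa20}, and we use this representative. If $g$ is also bounded and integrable, it follows that $\sum_k\sup_{[k,k+1]}g<\infty$. By Schur's test, the matrices
\[
\big(g(x+\alpha j-\lambda)\big)_{j\in\bZ,\,\lambda\in\Lambda}
\]
are then bounded from $\ell^2(\Lambda)$ to $\ell^2(\bZ)$, uniformly in $x$. Their entries are real. It therefore suffices to prove \eqref{eq:main} for a fixed real, finitely supported $c$ and almost every $x$, because we may let $c$ run through a countable dense set.

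The function $\alpha g(\alpha t)$ is again of the form \eqref{eq:bell}, with $\hat p(\xi/\alpha)$ in place of $\hat p(\xi)$ and with $\nu/\alpha$ in place of $\nu$. If we also replace $\Lambda$ by $\Lambda/\alpha$ and $d$ by $d/\alpha$, we see that it is enough to prove \eqref{eq:main} and \eqref{eq:A} for $\alpha=1$ and $d>1$.

Finally, suppose that $\mu$ is concentrated at $0$. Then $g$ is a multiple of $p$. Unless $g$ is a Gaussian, the product \eqref{eq:polya} contains a factor $(1+2\pi i\nu_1\xi)^{-1}$, which we move into the integral in \eqref{eq:bell}. The new measure $\mu$ is concentrated at $\nu_1\neq0$. So the constant \eqref{eq:A} is positive for a suitable factorization of every non-Gaussian $g$.

\subsection{The pre-Gramian.}
We use the standard fiberization of Gabor families \cite{janssen95,RS97}. For bounded $f$ with compact support, periodization and Parseval's identity give
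\begin{multline}\label{eq:fiber1}
\sum_{k,l\in\bZ}|\langle f,M_{\beta l}T_{\alpha k}g\rangle|^2\\
=\frac1\beta\int_0^{1/\beta}\sum_{j\in\bZ}\Big|\sum_{\lambda\in\beta^{-1}\bZ}f(x-\lambda)\,g(x+\alpha j-\lambda)\Big|^2dx .
\end{multline}
Likewise, for finitely many $\alpha$-periodic functions $\varphi_\lambda\in L^2(0,\alpha)$,
\begin{equation}\label{eq:fiber2}
\Big\|\sum_{\lambda}\varphi_\lambda\,T_\lambda g\Big\|_2^2=\int_0^\alpha\sum_{j\in\bZ}\Big|\sum_{\lambda}\varphi_\lambda(x)\,g(x+\alpha j-\lambda)\Big|^2dx .
\end{equation}

\subsection{Truncated exponentials.}
By a \emph{truncated exponential} we mean a probability density that is proportional to $e^{-at}$, $a\in\bR$, on an interval of length one and vanishes elsewhere. A difference operator on $\bZ$ turns $p$ into a limit of convolutions of such densities, that is, of exponential B-splines. This passage was used in Gabor analysis by Kloos and St\"ockler \cite{KlSt14}. We will apply the differences to the samples in \eqref{eq:main} rather than to the coefficients.

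\begin{lemma}\label{trunc}
Let $p$ be a probability measure of the form \eqref{eq:polya}. There is a finite real measure $r$ on $\bZ$ with the following properties.
\begin{itemize}
\item[(i)] $\hat r(1/2)=\|r\|\ge1$.
\item[(ii)] $B=r*p$ is a probability measure. It is the weak limit of measures $B_n$, each of which is the convolution of a point mass with finitely many truncated exponentials.
\end{itemize}
\end{lemma}

\begin{proof}
For $\nu\ne0$ put $q=e^{-1/|\nu|}$ and $r_\nu=(\delta_0-q\,\delta_{\sgn\nu})/(1-q)$. Then $r_\nu*e_\nu=e_\nu\chi_{[-1,1]}/(1-q)$ is a truncated exponential, and
\[
\hat r_\nu(1/2)=\|r_\nu\|=\frac{1+q}{1-q},\qquad \|r_\nu-\delta_0\|=\frac2{e^{1/|\nu|}-1}\le4\nu^2 .
\]
Since $\sum\nu_j^2<\infty$, the product $r=r_{\nu_1}*r_{\nu_2}*\cdots$ converges in norm. (The empty product is $\delta_0$.) We have $\hat r(1/2)=\prod_j\|r_{\nu_j}\|\ge\|r\|\ge\hat r(1/2)$, and (i) follows.

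Define probability measures $p_n$ by
\[
\hat p_n(\xi)=e^{-2\pi i\tau\xi}\Big(1+\frac{\gamma\xi^2}n\Big)^{-n}\prod_{j\le n}\frac{e^{2\pi i\nu_j\xi}}{1+2\pi i\nu_j\xi}.
\]
Up to a translation, $p_n$ is the convolution of the $e_{\nu_j}$, $j\le n$, and, if $\gamma>0$, of $n$ copies of $e_{\varepsilon_n}*e_{-\varepsilon_n}$, where $\varepsilon_n=(2\pi)^{-1}\sqrt{\gamma/n}$. Let $r^{(n)}$ be the convolution of the corresponding measures $r_\nu$. Then $B_n=r^{(n)}*p_n$ has the required form. Since $n\|r_{\pm\varepsilon_n}-\delta_0\|\to0$, we have $\|r^{(n)}-r\|\to0$. Hence $\hat B_n\to\hat r\hat p$ pointwise, and L\'evy's continuity theorem gives (ii).
\end{proof}

\subsection{The area form.}
Let $\cS$ be the space of real sequences $v=(v_j)_{j\in\bZ}$ with $\sum_j|v_{j+1}-v_j|<\infty$ whose limits satisfy $v_{-\infty}=-v_{+\infty}$. It contains all real sequences in $\ell^1(\bZ)$. For $v,w\in\cS$ we put
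\[
\omega(v,w)=\sum_{j\in\bZ}(v_{j+1}-v_{j-1})\,w_j .
\]
For finitely supported sequences this is, up to orientation, twice the signed area of the polygon with vertices $(v_j,w_j)$. The sum $\omega(v,w)+\omega(w,v)$ telescopes to $2v_{+\infty}w_{+\infty}-2v_{-\infty}w_{-\infty}=0$. Thus $\omega$ is skew-symmetric. In the same way $\sum_j(v_{j+1}^2-v_{j-1}^2)=0$, and so
\begin{equation}\label{eq:shift}
\omega\big(v,(v_{j+1})_j\big)=\frac12\sum_{j}(v_{j+1}-v_{j-1})^2\ge0 .
\end{equation}

We denote the samples of a function $F$ by $F[x]=(F(x+j))_{j\in\bZ}$. A finite real measure $\sigma$ has the primitive
\[
P\sigma(t)=\frac12\int\sgn(t-s)\,d\sigma(s).
\]
This function is bounded by $\|\sigma\|/2$, has variation at most $\|\sigma\|$, and has opposite limits at $\pm\infty$. Hence $P\sigma[x]\in\cS$, and we may define
\[
D_\sigma(x,y)=\omega\big(P\sigma[x],P\sigma[y]\big),\qquad x,y\in\bR .
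\]
Then $D_\sigma(y,x)=-D_\sigma(x,y)$ and $|D_\sigma|\le\|\sigma\|^2$. The same bounds show that $D_\sigma$ depends continuously on $\sigma$, from the total variation norm to the supremum norm. If $\sigma\in L^1(\bR)$, then $D_\sigma$ is a continuous function, because translation is continuous in $L^1(\bR)$. For every finite real measure $\rho$ we have $P(\rho*\sigma)=\rho*P\sigma$, and so, by Fubini's theorem,
\begin{equation}\label{eq:conv}
D_{\rho*\sigma}(x,y)=\iint D_\sigma(x-s,y-t)\,d\rho(s)\,d\rho(t).
\end{equation}
Now let $\phi\in L^1(\bR)$ be real and $\tilde\phi(t)=\phi(-t)$. Then \eqref{eq:conv} and \eqref{eq:shift} yield
\begin{equation}\label{eq:psd}
\iint D_\sigma(s,t+1)\,\phi(s)\phi(t)\,ds\,dt=D_{\tilde\phi*\sigma}(0,1)\ge0 .
\end{equation}

Let $\theta\ge0$. We say that a real function $f\in L^1(\bR)$ is \emph{$\theta$-positive} if
\[
D_f(x,y)\ge\theta\sin\pi(y-x)\qquad\text{whenever }0\le y-x\le1 .
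\]
This property is invariant under translations of $f$. It is also invariant under reflection, since $D_{\tilde f}(x,y)=D_f(-y,-x)$.

\section{Positivity.}

We begin with a single exponential. The gap condition $d>1$ enters the argument through the following proposition. For $\nu\ne0$ put
\[
\kappa(\nu)=\frac{e^{-1/|\nu|}}{|\nu|}\Big(1-e^{-2(d-1)/|\nu|}\Big),
\]
and put $\kappa(0)=0$.

\begin{prop}\label{base}
Let $\lambda_1<\dots<\lambda_n$ satisfy $\lambda_{k+1}-\lambda_k\ge d>1$, and let $c\in\bR^n$ and $\nu\ne0$. Then $f=\sum_kc_k\,e_\nu(\cdot-\lambda_k)$ is $\theta$-positive with
\[
\theta=\frac{\kappa(\nu)}{16\pi}\,\|c\|_2^2 .
\]
\end{prop}

\begin{proof}
After a reflection we may assume that $a=1/\nu>0$. We call the points $\lambda_k$ \emph{knots}, and the components of their complement \emph{cells}. On each cell $f$ is a constant multiple of $w(t)=e^{-at}$.

By continuity we may assume that $0<y-x<1$ and that no knot lies in $x+\bZ$ or in $y+\bZ$. These two progressions cut $\bR$ into the intervals
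\[
J_{2j}=(x+j,\,y+j),\qquad J_{2j+1}=(y+j,\,x+j+1).
\]
Put $X_i=\int_{J_i}f$ and $w_i=\int_{J_i}w$. Since $J_{i+2}=J_i+1$, we have $w_{i+2}=e^{-a}w_i$. Thus the ratios $w_{i\pm1}/w_i$ are bounded. As $(X_i)\in\ell^1(\bZ)$, all series below converge absolutely.

\emph{Step 1.} By skew-symmetry, $D_f(x,y)=\omega(Pf[x],Pf[y]-Pf[x])$. Therefore
\begin{align*}
D_f(x,y)&=\sum_j(X_{2j-2}+X_{2j-1}+X_{2j}+X_{2j+1})\,X_{2j}\\
&=\frac12\sum_j(X_{2j-2}+X_{2j})^2+\sum_iX_iX_{i+1}\ \ge\ \sum_iX_iX_{i+1}.
\end{align*}

\emph{Step 2.} Call the index $i$ \emph{free} if $J_i$ contains no knot. Two adjacent intervals have total length $1<d$. So if $i$ is not free, then $J_i$ contains exactly one knot, and $i-1$ and $i+1$ are free. In this case let $L_i$ and $R_i$ be the integrals of $w$ over the parts of $J_i$ to the left and to the right of the knot. Then
\[
X_i=\frac{L_i}{w_{i-1}}X_{i-1}+\frac{R_i}{w_{i+1}}X_{i+1}.
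\]
From the identity
\[
(sY+tZ)(Y+Z)=\frac{s+t}2(Y+Z)^2+\frac{s-t}2(Y^2-Z^2)
\]
we obtain
\begin{equation}\label{eq:knot}
X_{i-1}X_i+X_iX_{i+1}\ge\frac12\Big(\frac{L_i}{w_{i-1}}-\frac{R_i}{w_{i+1}}\Big)\big(X_{i-1}^2-X_{i+1}^2\big).
\end{equation}
If, on the other hand, $i$ and $i+1$ are both free, then $J_i$ and $J_{i+1}$ lie in the same cell. Hence $X_i/w_i=X_{i+1}/w_{i+1}$ and
\begin{equation}\label{eq:free}
X_iX_{i+1}=\frac12\,\frac{w_{i+1}}{w_i}X_i^2+\frac12\,\frac{w_i}{w_{i+1}}X_{i+1}^2 .
\end{equation}

Each product $X_iX_{i+1}$ occurs exactly once on the left of \eqref{eq:knot} or \eqref{eq:free}, and only squares with a free index occur on the right. We add these relations and collect the terms. Let $i$ be free and let $I$ be the cell that contains $J_i$. Put
\[
\eta_i^\pm=\frac1{w_{i\pm1}}\int_{I\cap J_{i\pm1}}w ,
\]
so that $\eta_i^\pm=1$ when $i\pm1$ is free. Whether or not the neighbors of $i$ are free, the coefficient of $X_i^2/2$ is
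\[
\eta_i^+\frac{w_{i+1}}{w_i}-(1-\eta_i^+)\frac{w_{i+1}}{w_{i+2}}+\eta_i^-\frac{w_{i-1}}{w_i}-(1-\eta_i^-)\frac{w_{i-1}}{w_{i-2}} .
\]
Since $w_{i+1}/w_{i+2}=w_{i-1}/w_i$ and $w_{i-1}/w_{i-2}=w_{i+1}/w_i$, we arrive at
\begin{equation}\label{eq:collect}
\sum_iX_iX_{i+1}\ge\frac12\sum_{i\text{ free}}(\eta_i^-+\eta_i^+-1)\,\frac{w_{i-1}+w_{i+1}}{w_i}\,X_i^2 .
\end{equation}

\emph{Step 3.} Let $E$ be the set of all $t$ for which $[t,t+1]$ contains no knot. For $t\in J_{i-1}$ we have $J_i\subseteq[t,t+1]$. Thus $E\cap J_{i-1}$ is empty unless $i$ is free.

Let $i$ be free, with cell $I$, and let $t\in J_{i-1}$. As $I$ meets $[t,t+1]$ and is longer than $1$, it contains at least one of the points $t$ and $t+1$. It contains both exactly when $t\in E$. With respect to the probability measure $w(t)\,dt/w_{i-1}$ on $J_{i-1}$, the sets $\{t\in I\}$ and $\{t+1\in I\}$ have measure $\eta_i^-$ and $\eta_i^+$, respectively. Consequently
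\[
(\eta_i^-+\eta_i^+-1)\,w_{i-1}=\int_{E\cap J_{i-1}}w(t)\,dt\ \ge0 .
\]
Write $f=hw$ on $I$ with a constant $h$. Then $X_i^2/w_i=h^2w_i$. Since $w$ decreases, $w_i\ge|J_i|\,w(t+1)$ for $t\in J_{i-1}$. So the $i$-th term of the sum on the right of \eqref{eq:collect} is at least
\[
|J_i|\int_{E\cap J_{i-1}}f(t)f(t+1)\,dt .
\]
The integrand is non-negative on $E$. The length $|J_i|$ equals $y-x$ or $1-(y-x)$, and both numbers are at least $\pi^{-1}\sin\pi(y-x)$. Together with Step~1 this gives
\begin{equation}\label{eq:E}
D_f(x,y)\ge\frac{\sin\pi(y-x)}{2\pi}\int_Ef(t)f(t+1)\,dt .
\end{equation}

\emph{Step 4.} Let $m_k$ be the right-hand limit of $f$ at $\lambda_k$. The set $E$ contains the disjoint intervals $(\lambda_k,\lambda_k+d-1)$, and therefore
\[
\int_Ef(t)f(t+1)\,dt\ge\|m\|_2^2\;e^{-a}\,\frac{1-e^{-2a(d-1)}}{2a}.
\]
The jumps of $f$ are $ac_1=m_1$ and $ac_k=m_k-e^{-a(\lambda_k-\lambda_{k-1})}m_{k-1}$ for $k\ge2$. Hence $a\|c\|_2\le2\|m\|_2$, and the integral is at least $\kappa(\nu)\|c\|_2^2/8$. The proposition now follows from \eqref{eq:E}.
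\end{proof}

\section{Smoothing.}

We now bring in the totally positive factor. A convolution averages $D_f$ over points $(s,t)$ that may lie outside the strip $0\le t-s\le1$, where the sign of $D_f$ is unknown. For a truncated exponential, the part below the strip cancels by skew-symmetry, much as in the reflection argument of Karlin and McGregor \cite{KM59}. The part above the strip is absorbed in the sum of squares \eqref{eq:psd}.

\begin{lemma}\label{step}
If $f$ is $\theta$-positive and $b$ is a truncated exponential, then $b*f$ is $\theta|\hat b(1/2)|^2$-positive.
\end{lemma}

\begin{proof}
After a translation, $b(t)=Ne^{-at}\chi_{[0,1]}(t)$ with $a\in\bR$ and $N>0$. The kernel
\[
K(s,t)=D_f(s,t)-\theta\sin\pi(t-s)
\]
is skew-symmetric, and it is non-negative for $0\le t-s\le1$. It also satisfies the inequality in \eqref{eq:psd}, because $\sin\pi(t+1-s)=-\sin\pi(t-s)$ is skew-symmetric in $(s,t)$ and contributes nothing to that integral. Furthermore,
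\[
\iint\sin\pi\big((y-t)-(x-s)\big)\,b(s)b(t)\,ds\,dt=|\hat b(1/2)|^2\sin\pi(y-x).
\]
Hence \eqref{eq:conv} gives
\begin{multline*}
D_{b*f}(x,y)-\theta|\hat b(1/2)|^2\sin\pi(y-x)\\
=N^2e^{-a(x+y)}\int_{x-1}^x\int_{y-1}^ye^{a(s+t)}K(s,t)\,dt\,ds .
\end{multline*}

Let $0\le y-x\le1$, and put $I=[x-1,y-1]$ and $J=[y-1,x]$. Then $s$ runs over $I\cup J$ and $t$ runs over $J\cup(I+1)$, so the domain of integration consists of four rectangles. The rectangles $I\times J$ and $J\times(I+1)$ lie in the strip $0\le t-s\le1$, where $K\ge0$. The integral over $J\times J$ vanishes by skew-symmetry. The integral over $I\times(I+1)$ equals
\[
e^a\iint K(s,t+1)\,\phi(s)\phi(t)\,ds\,dt,\qquad\phi(s)=e^{as}\chi_I(s),
\]
and is non-negative by \eqref{eq:psd}.
\end{proof}

\begin{prop}\label{smooth}
Let $B$ be the measure of Lemma~\ref{trunc}. If $f$ is $\theta$-positive, then $B*f$ is $\theta|\hat B(1/2)|^2$-positive.
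\end{prop}

\begin{proof}
By repeated use of Lemma~\ref{step}, $B_n*f$ is $\theta|\hat B_n(1/2)|^2$-positive. The kernel $D_f$ is bounded and continuous, and $B_n\otimes B_n\to B\otimes B$ weakly. So $D_{B_n*f}\to D_{B*f}$ pointwise by \eqref{eq:conv}. Since also $\hat B_n(1/2)\to\hat B(1/2)$, the inequality passes to the limit.
\end{proof}

It remains to sum over $\nu$.

\begin{proof}[Proof of Theorem~\ref{gap}]
Assume first that $g$ is not a Gaussian. By Section~\ref{sec:red} we may assume that $\alpha=1$ and that $c\neq0$ is real and finitely supported. Let $r$ and $B=r*p$ be as in Lemma~\ref{trunc}, and put
\[
u=\sum_\lambda c_\lambda\delta_\lambda,\qquad F=g*u,\qquad U=P(B*u),\qquad f_\nu=B*e_\nu*u .
\]
We must bound $\|F[x]\|_2$ from below. By \eqref{eq:bell},
\begin{equation}\label{eq:mix}
r*F=\int f_\nu\,d\mu(\nu).
\end{equation}

\emph{Step 1.} For $\mu$-almost every $\nu$, the function $f_\nu$ is $\theta_\nu$-positive with
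\[
\theta_\nu=\frac{\kappa(\nu)}{16\pi}\,|\hat B(1/2)|^2\,\|c\|_2^2 .
\]
For every $\nu\ne0$ this follows from Propositions~\ref{base} and~\ref{smooth}. The value $\nu=0$ matters only if $\mu(\{0\})>0$. In that case $p$ is absolutely continuous, because $\mu(\{0\})\,p\le g$ as measures. Then $f_0\in L^1(\bR)$, and $f_\nu=e_\nu*f_0\to f_0$ in $L^1(\bR)$ as $\nu\to0$. Hence $f_0$ is $0$-positive, as claimed.

\emph{Step 2.} Fix such a $\nu$ and put $W=Pf_\nu=e_\nu*U$. The map $s\mapsto f_\nu[s]$ is locally integrable with values in $\ell^1(\bZ)$. For $0<\varepsilon\le1$ we have
\[
\theta_\nu\sin\pi\varepsilon\le\omega\big(W[x],W[x+\varepsilon]-W[x]\big)=\omega\Big(W[x],\int_x^{x+\varepsilon}f_\nu[s]\,ds\Big).
\]
We divide by $\varepsilon$ and let $\varepsilon\to0$. At every Lebesgue point $x$ we find that $\omega(W[x],f_\nu[x])\ge\pi\theta_\nu$.

By \eqref{eq:ode}, $U=W+\nu f_\nu$ almost everywhere. Since $\omega(f_\nu[x],f_\nu[x])=0$, we conclude that
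\begin{equation}\label{eq:key}
\omega\big(U[x],f_\nu[x]\big)=\omega\big(W[x],f_\nu[x]\big)\ge\pi\theta_\nu\qquad\text{for almost every }x .
\end{equation}

\emph{Step 3.} The sequence $U[x]$ in \eqref{eq:key} does not depend on $\nu$. The integral of $\|f_\nu[x]\|_1$ over an interval of length one is at most $\|u\|$, so we may integrate \eqref{eq:key} with respect to $\mu$ and use Fubini's theorem. In view of \eqref{eq:mix}, we obtain for almost every $x$
\begin{equation}\label{eq:lower}
\omega\big(U[x],(r*F)[x]\big)\ge\frac1{16}\,|\hat B(1/2)|^2\,\|c\|_2^2\int\kappa\,d\mu .
\end{equation}

\emph{Step 4.} To bound the left-hand side from above, we write
\[
U(x+j+1)-U(x+j-1)=\sum_\lambda c_\lambda\,(B*\psi)(x+j-\lambda),
\]
where $\psi(t)=\frac12(\sgn(t+1)-\sgn(t-1))$. For every $t$ we have $\sum_j\psi(t+j)=2$, and $\sum_\lambda\psi(t-\lambda)\le2$ because $d>1$. As $B$ is a probability measure, $B*\psi\geq0$ satisfies the same two relations. By Schur's test, the sequence above has $\ell^2$-norm at most $2\|c\|_2$. Moreover, $\|(r*F)[x]\|_2\le\|r\|\,\|F[x]\|_2$, because $r$ is supported on $\bZ$. Hence
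\[
\omega\big(U[x],(r*F)[x]\big)\le2\,\|c\|_2\,\|r\|\,\|F[x]\|_2 .
\]
By Lemma~\ref{trunc}(i), $|\hat B(1/2)|=\|r\|\,|\hat p(1/2)|$ and $\|r\|\ge1$. Comparing with \eqref{eq:lower}, we get
\[
\|F[x]\|_2\ge\frac1{32}\,|\hat p(1/2)|^2\,\|c\|_2\int\kappa\,d\mu
\]
for almost every $x$. This is \eqref{eq:main} with the constant \eqref{eq:A}.

Finally, let $g$ be a Gaussian. The set $\Lambda\times\alpha^{-1}\bZ$ is separated and has upper Beurling density at most $\alpha/d<1$. By the interpolation theorem of Seip and Wallst\'en \cite{SW92}, the time-frequency shifts of $g$ along such a set form a Riesz sequence. We apply \eqref{eq:fiber2} with $\varphi_\lambda=c_\lambda\varphi$ and arbitrary $\varphi\in L^2(0,\alpha)$, and we obtain \eqref{eq:main} for almost every $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{new}]
Let $\alpha\beta<1$. Then Theorem~\ref{gap} applies to $\Lambda=\beta^{-1}\bZ$ and $d=1/\beta$. We insert \eqref{eq:main} with $c_\lambda=f(x-\lambda)$ into \eqref{eq:fiber1} and obtain
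\[
\sum_{k,l\in\bZ}|\langle f,M_{\beta l}T_{\alpha k}g\rangle|^2\ge\frac{A^2}\beta\,\|f\|_2^2
\]
for bounded $f$ with compact support. The upper frame bound follows in the same way from the Schur estimate in Section~\ref{sec:red}. Both inequalities extend to $L^2(\bR)$ by density, so $\gab$ is a frame.

We saw in Section~\ref{sec:red} that $\sum_k\sup_{[k,k+1]}g<\infty$. If $g$ is continuous, the density theorem and the Balian--Low theorem \cite{heil07} therefore exclude frames with $\alpha\beta\ge1$.
\end{proof}

Corollary~\ref{examples} follows, because the listed windows are continuous and integrable, and because $\cG(\hat g,\beta,\alpha)$ is a frame exactly when $\gab$ is. We close with the consequences of Theorem~\ref{gap} for non-uniform sets.

\begin{cor}\label{interp}
Let $g$ be bounded, integrable, and bell-shaped, and let $\Lambda\subseteq\bR$ satisfy $\inf_{\lambda\ne\lambda'}|\lambda-\lambda'|>\alpha$.
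\begin{itemize}
\item[(i)] The family $\{M_{l/\alpha}T_\lambda g:\lambda\in\Lambda,\ l\in\bZ\}$ is a Riesz sequence in $L^2(\bR)$.
\item[(ii)] If $g$ is continuous, then for every $y\in\ell^2(\Lambda)$ there is a sequence $a\in\ell^2(\bZ)$ such that $\sum_ja_j\,g(\lambda-\alpha j)=y_\lambda$ for all $\lambda\in\Lambda$.
\end{itemize}
\end{cor}

\begin{proof}
Part (i) follows from \eqref{eq:fiber2}, applied to trigonometric polynomials $\varphi_\lambda$, together with \eqref{eq:main} and the Schur estimate.

For (ii) we apply Theorem~\ref{gap} to the bell-shaped function $g(-t)$. For finitely supported $c$, the left-hand side of \eqref{eq:main} is a locally uniformly convergent series of continuous functions of $x$. So \eqref{eq:main} holds at $x=0$. Thus the matrix $(g(\lambda-\alpha j))_{j,\lambda}$ is bounded and bounded below on $\ell^2(\Lambda)$, and its transpose maps $\ell^2(\bZ)$ onto $\ell^2(\Lambda)$.
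\end{proof}

The gap condition in (i) is sharp for every continuous $g$. For $\Lambda=\alpha\bZ$ a Riesz sequence would be a frame at the critical density, by \eqref{eq:fiber2} and \eqref{eq:fiber1}, and this contradicts Theorem~\ref{new}.

\begin{thebibliography}{99}

\bibitem{BK25}
Yu.~Belov and A.~Kulikov, \emph{Gabor frames for functions supported on a semi-axis}, arXiv:2505.14207.

\bibitem{BKL23}
Yu.~Belov, A.~Kulikov, and Yu.~Lyubarskii, \emph{Gabor frames for rational functions}, Invent. Math. \textbf{231} (2023), 431--466.

\bibitem{Bon92}
L.~Bondesson, \emph{Generalized Gamma Convolutions and Related Classes of Distributions and Densities}, Lecture Notes in Statistics 76, Springer, 1992.

\bibitem{BFP82}
C.~de Boor, S.~Friedland, and A.~Pinkus, \emph{Inverses of infinite sign regular matrices}, Trans. Amer. Math. Soc. \textbf{274} (1982), 59--68.

\bibitem{Dau90}
I.~Daubechies, \emph{The wavelet transform, time-frequency localization and signal analysis}, IEEE Trans. Inform. Theory \textbf{36} (1990), 961--1005.

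\bibitem{DGLST}
J.~de Dios Pont, K.~Gr\"ochenig, L.~Liehr, I.~Shafkulovska, and M.~A. Taylor, \emph{Gabor frames of totally positive functions: a complete characterization}, arXiv:2608.04992.

\bibitem{FP26}
M.~Faulhuber and P.~Petersen, \emph{The frame set of the first Hermite function}, arXiv:2609.02610.

\bibitem{book}
K.~Gr\"ochenig, \emph{Foundations of Time-Frequency Analysis}, Birkh\"auser, 2001.

\bibitem{Gr14}
K.~Gr\"ochenig, \emph{The mystery of Gabor frames}, J. Fourier Anal. Appl. \textbf{20} (2014), 865--895.

\bibitem{Gr23}
K.~Gr\"ochenig, \emph{Totally positive functions and Gabor frames over rational lattices}, arXiv:2301.00857.

\bibitem{GRS18}
K.~Gr\"ochenig, J.~L. Romero, and J.~St\"ockler, \emph{Sampling theorems for shift-invariant spaces, Gabor frames, and totally positive functions}, Invent. Math. \textbf{211} (2018), 1119--1148.

\bibitem{GS13}
K.~Gr\"ochenig and J.~St\"ockler, \emph{Gabor frames and totally positive functions}, Duke Math. J. \textbf{162} (2013), 1003--1031.

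\bibitem{heil07}
C.~Heil, \emph{History and evolution of the density theorem for Gabor frames}, J. Fourier Anal. Appl. \textbf{13} (2007), 113--166.

\bibitem{Ing36}
A.~E. Ingham, \emph{Some trigonometrical inequalities with applications to the theory of series}, Math. Z. \textbf{41} (1936), 367--379.

\bibitem{janssen95}
A.~J.~E.~M. Janssen, \emph{Duality and biorthogonality for Weyl--Heisenberg frames}, J. Fourier Anal. Appl. \textbf{1} (1995), 403--436.

\bibitem{janssen96}
A.~J.~E.~M. Janssen, \emph{Some Weyl--Heisenberg frame bound calculations}, Indag. Math. \textbf{7} (1996), 165--183.

\bibitem{JS02}
A.~J.~E.~M. Janssen and T.~Strohmer, \emph{Hyperbolic secants yield Gabor frames}, Appl. Comput. Harmon. Anal. \textbf{12} (2002), 259--267.

\bibitem{KM59}
S.~Karlin and J.~McGregor, \emph{Coincidence probabilities}, Pacific J. Math. \textbf{9} (1959), 1141--1164.

\bibitem{KlSt14}
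T.~Kloos and J.~St\"ockler, \emph{Zak transforms and Gabor frames of totally positive functions and exponential B-splines}, J. Approx. Theory \textbf{184} (2014), 209--237.

\bibitem{Kwa20}
M.~Kwa\'snicki, \emph{A new class of bell-shaped functions}, Trans. Amer. Math. Soc. \textbf{373} (2020), 2255--2280.

\bibitem{KS22}
M.~Kwa\'snicki and T.~Simon, \emph{Characterisation of the class of bell-shaped functions}, Math. Z. \textbf{301} (2022); arXiv:1910.07752.

\bibitem{LST26}
L.~Liehr, I.~Shafkulovska, and M.~A. Taylor, \emph{Derivatives of theta functions and a problem of Lyubarskii and Nes}, arXiv:2609.27846.

\bibitem{lyub92}
Yu.~I. Lyubarskii, \emph{Frames in the Bargmann space of entire functions}, in: Entire and Subharmonic Functions, Adv. Soviet Math. 11, Amer. Math. Soc., 1992, 167--180.

\bibitem{RS97}
A.~Ron and Z.~Shen, \emph{Weyl--Heisenberg frames and Riesz bases in $L_2(\bR^d)$}, Duke Math. J. \textbf{89} (1997), 237--282.

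\bibitem{sch51}
I.~J. Schoenberg, \emph{On P\'olya frequency functions. I. The totally positive functions and their Laplace transforms}, J. Analyse Math. \textbf{1} (1951), 331--374.

\bibitem{SW92}
K.~Seip and R.~Wallst\'en, \emph{Density theorems for sampling and interpolation in the Bargmann--Fock space. II}, J. Reine Angew. Math. \textbf{429} (1992), 107--113.

\end{thebibliography}

\end{document}
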